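# The Dual Aldous–Hoover Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Aldous–Hoover Theorem describes the random arrays whose law is preserved by injections of the index set. The dual symmetry concerns random fields on the words over a finite alphabet, whose law is preserved on passing to a combinatorial subspace. By the Graham–Rothschild Theorem, every finite-valued random field on sufficiently long words approximately contains such a field.

We prove a representation theorem for every alphabet. Each such field can be sampled by repeatedly choosing a uniformly random solution of a system of linear equations over the circle. We also prove a dual Ryll-Nardzewski Theorem: invariance under ordered subspaces already implies invariance under all permutations of the coordinates.

## 1 Introduction

The Aldous–Hoover Theorem [Al, Ho] says that a row-column exchangeable matrix can be sampled as
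$$X_{ij}=f(\alpha,\xi_i,\eta_j,\zeta_{ij})$$
from independent uniform variables. Chen, Fritz, Gonda, Klingler and Lorenzin [CFGKL] derive it from a few conditional independence relations, organized as an ordered Markov property. They propose this route for more complicated symmetries.

The aim of this paper is to treat the symmetry in which subsets are replaced by partitions, and injections by surjections. The random variables $X(w)$ are indexed by words $w\in\Sigma^n$ over an alphabet with $k$ letters. Their joint law should not change when we freeze some coordinates and tie others together, that is, when we pass to a **combinatorial subspace**. Processes of this kind were introduced by Furstenberg and Katznelson [FK2] to prove the density Hales–Jewett Theorem.

For an intuitive picture, let $w$ assign $n$ tasks to $k$ teams, and let $X(w)$ be the outcome. We assume that bundling tasks, or assigning some in advance, does not affect the statistics. The Aldous–Hoover formula suggests that the outcome depends only on independent noise, with one variable for each coarse view of $w$ in which some teams are not told apart:
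$$X(w)=f\big((\xi_{\sigma,\sigma(w)})_\sigma\big).\tag{1}$$
Here $\sigma$ runs over the equivalence relations on $\Sigma$, and $\sigma(w)$ is the induced word over $\Sigma/\sigma$.

This guess is false. With independent uniform phases $\theta_0$ and $\theta_i(a)$, the process
$$X(w)=\theta_0\,\theta_1(w_1)\cdots\theta_n(w_n)\tag{2}$$
has the required symmetry. It is pairwise independent, yet $X(aa)X(bb)=X(ab)X(ba)$. For $k=2$, a pairwise independent process of the form (1) is iid. Our main result (Theorem 3.2) says that linear constraints of this kind are the only missing ingredient.

**Theorem.** *Over any finite alphabet, a process is invariant under ordered combinatorial subspaces if and only if it is a pointwise function of a countable tower of subspace-invariant arrays, in which each layer is a uniformly random solution of linear equations over the circle determined by the earlier layers.*

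For two letters, and with reflections added to the symmetry, Candela and Szegedy [CS] obtained a representation by compact nilspaces; see also [CGS]. For larger alphabets, the closest results I know are Austin's description of the law on a single line [Au1] and the correlation theorems of Dodos and Tyros [DT]. Neither gives a representation of the whole law.

Three limitations should be stated. The proof is measure-theoretic rather than synthetic. It does not give formulas for the equations, as nilspaces do for two letters. Finally, [FK2, Au1] assume invariance only under subspaces whose variables occupy successive intervals, and that larger class is not classified here.

### Summary

Section 2.2 proves the **Dual Ryll-Nardzewski Theorem**, adapting the energy increment and letter replacement arguments of Austin [Au1, Au2]. It allows us to work with homeomorphisms of the Cantor set (Section 2.3), where conditional expectations commute as in [JT]. Sections 2.4–2.6 adapt the box seminorms of [HK, H], the compact extensions of Furstenberg and Zimmer [Fu, Zim], and the sated extensions of [Au1].

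The theorem is stated in Section 3.1. Section 3.2 shows that box seminorms are controlled by towers of circle-valued eigenfunctions. It uses Host's magic extension [H] and a version of the edge commutator argument of Host and Kra [HK]. Ziegler [Zie] recently proved a related abelian extension theorem for ergodic actions of countable abelian groups, under a quasirandomness hypothesis. Section 3.3 establishes three independence lemmas, the second modelled on the primitive extensions of [FK1]. Section 3.4 assembles the proof.

## 2 Preliminaries

Throughout, $\Sigma$ has $k\ge2$ letters, $[n]=\{1,\dots,n\}$, and $\mathbb T$ is the unit circle. All σ-algebras are taken modulo null sets, and $f\in\mathcal Y$ means that $f$ is $\mathcal Y$-measurable.

### 2.1 Subspaces and the Relevant Symmetries

An $r$-dimensional **subspace** of $\Sigma^n$ is a map $v\colon[n]\to\Sigma\sqcup[r]$ whose image contains $[r]$. The elements of $[r]$ are its variables. It is **ordered** if they first occur in the order $1,\dots,r$.

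We compose subspaces by extending them by the identity on $\Sigma$. Words are the $0$-dimensional subspaces, and for $w\in\Sigma^r$ the word $w\circ v\in\Sigma^n$ is obtained by substitution.

**Definition 2.1.** A **word process** specifies, for each $n\ge0$, the law of a family $(X(w))_{w\in\Sigma^n}$ with values in a fixed standard Borel space. It is **contractable** if
$$(X(w\circ v))_{w\in\Sigma^r}\overset d=(X(w))_{w\in\Sigma^r}$$
for every ordered $r$-dimensional subspace $v$ of every $\Sigma^n$. It is **exchangeable** if this holds for all subspaces.

### 2.2 A Dual Ryll-Nardzewski Theorem

**Theorem 2.2.** *Every contractable word process is exchangeable.*

*Proof.* It suffices to prove invariance under permutations of $[n]$.

A *coloured process* over a finite alphabet $\Lambda$ specifies a law of $(U(z))_{z\in\Lambda^m}$ for every colour sequence $\kappa\in[n]^m$. These laws must be consistent under all ordered subspaces in which each variable occupies positions of a single colour, which it inherits. In particular, the law of a single $U(z)$ is always the same. Write $\mathbf a$ for the word $a\cdots a$ of length $n$.

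*Claim. For $A\subseteq\Lambda$, the law of $(U(\mathbf a))_{a\in A}$ is the same for all $\kappa$ that are permutations of $[n]$.*

The claim implies the theorem. Take $\Lambda=\Sigma^n$, and let $U(z)$ be $X$ evaluated at the word whose $p$-th letter is $z_p(\kappa_p)$. Then $U(\mathbf a)=X(a\circ\kappa)$.

We prove the claim for all coloured processes by induction on $|A|$, the case $|A|=1$ being clear. Let $A=\{0,\dots,s\}$, fix real functions $f_1,\dots,f_s$ bounded by $1$, and set
$$\psi_\kappa=\mathbb E_\kappa\Big[\prod_{j=1}^sf_j(U(\mathbf j))\ \Big|\ U(\mathbf 0)\Big].$$
Suppose that $\delta=\|\psi_\kappa-\psi_{\kappa'}\|_2>0$.

An extension of $U$ is a coloured process of which $U$ is a pointwise function. Passing to an extension replaces $\psi_\kappa$ by a function whose conditional expectation is $\psi_\kappa$. We may thus assume that $\|\psi_\kappa\|_2^2+\|\psi_{\kappa'}\|_2^2$ is within $\epsilon^2$ of its supremum over all extensions. Then $\phi=(\psi_\kappa-\psi_{\kappa'})/2$ has norm at least $\delta/2$, and it changes by at most $\epsilon$ in any further extension. Exchanging $\kappa$ and $\kappa'$ if necessary, we have $|\langle\phi,\psi_\kappa\rangle|\ge\delta^2/4$.

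Append groups of $n$ positions, coloured $1,\dots,n$, indexed by $(j,g)\in[s]\times[N]$ in lexicographic order. For $\gamma\in[N]^s$, let $z(a,\gamma)$ have the letter $a$ on the first $n$ positions and on the groups $(j,\gamma_j)$, and the letter $j$ on every other group $(j,g)$. For each $\gamma$, the family $(U(z(a,\gamma)))_{a\in A}$ has the law of $(U(\mathbf a))_{a\in A}$. Moreover, $z(j,\gamma)$ does not depend on $\gamma_j$. Averaging over $\gamma$, applying Cauchy–Schwarz once for each $\gamma_j$, and letting $N\to\infty$ gives
$$\beta:=\mathbb E\prod_{\varepsilon\in\{0,1\}^s}\phi(U(z_\varepsilon))\ \ge\ (\delta^2/4)^{2^s}.$$
Here $z_\varepsilon$ consists of two groups for each $j$, which carry the letters $(0,j)$ if $\varepsilon_j=0$ and $(j,0)$ if $\varepsilon_j=1$.

Let $r_\varepsilon$ replace each letter $j$ with $\varepsilon_j=1$ by $0$, and define
$$U'(z)=\big(U(z_\varepsilon\,r_\varepsilon(z))\big)_{\varepsilon\in\{0,1\}^s}.$$
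This is a coloured process. Indeed, a constant letter $j\in[s]$ in $z$ behaves, as a function of $\varepsilon$, like the position of the same colour in the second group for $j$. It can therefore be tied to that earlier position. The component $U'_0$ is a copy of $U$, so $U'$ is an extension.

The function $h=\prod_{\varepsilon\neq0}\phi(U'_\varepsilon)$ satisfies $\langle h,\phi\rangle=\beta$. If $\varepsilon_j=1$, then $U'_\varepsilon(\mathbf0)=U'_\varepsilon(\mathbf j)$, so $h(U'(\mathbf0))$ is a function of $U'(\mathbf1),\dots,U'(\mathbf s)$. By induction, $h$ is orthogonal to the version of $\phi$ computed in $U'$. Hence $\beta\le\epsilon$, a contradiction for small $\epsilon$. ∎

### 2.3 Systems and Insensitivity

Let $C$ be the Cantor set. A **partition** is a finite clopen partition of $C$. For a finite set $P\subseteq C$ of marked points, let $G_P$ be the group of homeomorphisms fixing $P$ pointwise. If the blocks of two partitions can be matched so that matching blocks contain the same marked points, then an element of $G_P$ realizes the matching.

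**Definition 2.3.** A **$P$-system** is a standard probability space $\Omega$ with a measure-preserving action of $G_P$, modulo null sets, such that the local functions are dense in $L^2$. A function is **local** if it is $\mathcal F_\pi$-measurable for some partition $\pi$, where $\mathcal F_\pi$ consists of the events fixed by every $g$ that preserves each block of $\pi$.

A **factor** is an invariant σ-algebra. Factors, countable relatively independent products, and inverse limits of sequences of $P$-systems are $P$-systems. A $P$-system is also a $P'$-system for $P'\supseteq P$.

A continuous surjection $\varphi\colon C\to C$ fixing $P$ induces a measure-preserving embedding $\iota_\varphi$ of $L^2(\Omega)$ into itself. On $\mathcal F_\pi$ it agrees with any $g\in G_P$ that maps each block $A$ to $\varphi^{-1}A$. We have $\iota_\varphi\iota_\psi=\iota_{\psi\circ\varphi}$.

A **swap** is an involution that exchanges two disjoint nonempty clopen sets avoiding $P$ and fixes everything else. A **move sequence** for a pair $e=\{p,q\}$ is a sequence of swaps $t_i$ with pairwise disjoint supports, whose two sets shrink to $p$ and $q$ without containing them.

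**Lemma 2.4.** *If $f\in L^2(\mathcal F_\pi)$, then $t_if\to\mathbb E[f\mid\mathcal F_{\pi'}]$ weakly, where $\pi'$ merges the blocks of $p$ and $q$.*

*Proof.* We may assume that these blocks $A,B$ are distinct. Let $H$ be the group preserving the blocks of $\pi'$, and put $f_0=\mathbb E[f\mid\mathcal F_{\pi'}]$. Say that $g,g'\in H$ are in general position if each of $gA,gB$ meets each of $g'A,g'B$. All such pairs have the same intersection pattern, so $\langle gf,g'f\rangle$ equals a constant $c$.

Given finitely many elements of $H$, some $g\in H$ is in general position with all of them. By the mean ergodic theorem, $f_0$ is a norm limit of convex combinations of $H$-translates of $f$. Since $\langle gf,f_0\rangle=\|f_0\|_2^2$ for every $g\in H$, it follows that $c=\|f_0\|_2^2$. Distinct late $t_i$ are in general position, so the vectors $t_if-f_0$ are eventually pairwise orthogonal. ∎

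For an equivalence relation $R$ on $P$, let $\mathcal I_R$ be generated by those $\mathcal F_\pi$ for which $R$-related points lie in the same block. Its measurable functions are called **$R$-insensitive**, and we put $E_R=\mathbb E[\,\cdot\mid\mathcal I_R]$. We identify a pair $e$ with the relation it generates.

By Lemma 2.4, $t_i\to E_e$ weakly, so $f$ is $e$-insensitive exactly when $t_if\to f$. Moreover, $E_RE_{R'}=E_{R\vee R'}$, and $E_R$ commutes with the conditional expectation onto any factor. The lemma also applies to unmarked $p,q$. Thus $\mathcal I_R$ is the same whether a system is viewed as a $P$-system or as a system for a subset of $P$.

A **gluing** from $P'$ to $P$ is a continuous surjection $\varphi\colon C\to C$ with $\varphi(P')=P$ that identifies only points of $P'$. Let $K$ be the relation it induces on $P'$. Elements of $G_{P'}$ descend to $G_P$, so every $P$-system becomes a $P'$-system.

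**Lemma 2.5.** *This is an equivalence between $P$-systems and $P'$-systems in which every function is $K$-insensitive. If $\Sigma\subseteq P\cap P'$ and $\varphi$ fixes $\Sigma$, then for every $\Sigma$-system $\Omega$, the map $\iota_\varphi$ is an isomorphism from $\Omega$, viewed as a $P'$-system in this way, onto $\mathcal I_K$.*

*Proof.* The partitions that do not separate $K$-related points are exactly the preimages under $\varphi$. On a given partition, every element of $G_P$ agrees with one that descends from $G_{P'}$. This defines the inverse construction on local functions, and it also gives the second statement. ∎

In particular, $\mathcal I_R$ can be regarded as a system with marked set $P/R$.

### 2.4 Box Seminorms

For a list $D=(e_1,\dots,e_m)$ of pairs in $P$, define systems by $\Omega^{[\emptyset]}=\Omega$ and $\Omega^{[D,e]}=\Omega^{[D]}\times_{\mathcal I_e}\Omega^{[D]}$. For bounded functions $f_\varepsilon$, indexed by $\varepsilon\in\{0,1\}^m$, let $\Lambda_D(f)$ be the integral of $\bigotimes_\varepsilon f_\varepsilon$ over $\Omega^{[D]}$.

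Suppose that all $f_\varepsilon$ are $\mathcal F_\pi$-measurable, where $\pi$ separates the points of $P$. Then Lemma 2.4 and induction give
$$\Lambda_D(f)=\int\prod_\varepsilon t_1^{\varepsilon_1}\cdots t_m^{\varepsilon_m}f_\varepsilon.\tag{3}$$
Here $t_1,\dots,t_m$ are any swaps with disjoint supports such that $t_i$ exchanges subsets of the two blocks containing $e_i$. Consequently, $\Lambda_D$ is invariant under reflections of the cube, and under permuting the directions together with $D$.

Define $\|f\|_D^{2^m}$ by placing $f$ at the even vertices and $\bar f$ at the odd ones. Repeated Cauchy–Schwarz, as in [H], gives
$$|\Lambda_D(f)|\le\prod_\varepsilon\|f_\varepsilon\|_D,\qquad\Big|\int f\,g_1\cdots g_m\Big|\le\|f\|_D\quad\text{if }g_i\in\mathcal I_{e_i},\ |g_i|\le1.\tag{4}$$

The **dual function** of $(f_\varepsilon)_{\varepsilon\ne0}$ is the bounded function $\mathcal D(f)$ with $\int f_0\mathcal D(f)=\Lambda_D(f)$ for all $f_0$. By (3), it lies in every factor containing the $f_\varepsilon$, and it does not depend on the ambient system.

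### 2.5 Eigenfunctions

Fix a $P$-system $\Omega$, a factor $\mathcal Y$ with fibre measures $\mu_y$, and a relation $R$ on $P$. A **kernel** is a square-integrable function on $\Omega\times_{\mathcal Y}\Omega$. It acts on each $L^2(\mu_y)$ as a Hilbert–Schmidt operator. Products, adjoints and spectral projections of insensitive kernels are insensitive, since these operations commute with $G_P$. We truncate on insensitive $\mathcal Y$-measurable sets when integrability requires it.

Let $\mathcal H_R$ consist of the functions that lie fibrewise in the closed span of the ranges of $R$-insensitive kernels. If $f\perp\mathcal H_R$ has bounded fibre norms, then
$$E_R(f\otimes\bar f)=0,\tag{5}$$
because $A=E_R(f\otimes\bar f)$ satisfies $\|A\|_2^2=\langle Af,f\rangle$. For a move sequence for $e$ we also have
$$\big\|\mathbb E[t_if\cdot\bar f\mid\mathcal Y]\big\|_2\longrightarrow\|E_e(f\otimes\bar f)\|_2.\tag{6}$$

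**Definition 2.6.** Let $\mathbb U$ be a countable product of unitary groups. A map $U\colon\Omega\to\mathbb U$ is an **$R$-eigenfunction over $\mathcal Y$** if $U(x)^{-1}U(x')$ is $R$-insensitive on $\Omega\times_{\mathcal Y}\Omega$. It is **scalar** if $\mathbb U=\mathbb T$.

For a single unitary group, put $u_i=(t_iU)U^{-1}$. Then $t_i$ moves $U(x)^{-1}U(x')$ by exactly $\sqrt2\,\|u_i-\mathbb E[u_i\mid\mathcal Y]\|_2$. So $U$ is an eigenfunction exactly when $u_i$ is asymptotically $\mathcal Y$-measurable for each pair in $R$. This property persists when $\Omega$ and $\mathcal Y$ are enlarged. The scalar eigenfunctions form a $G_P$-invariant group that is closed in $L^2$.

**Lemma 2.7.** *Suppose that $\mathcal I_R\subseteq\mathcal Y$, and let $U$ be an $R$-eigenfunction over $\mathcal Y$.*

1. *Given $\mathcal Y$, the variable $U$ is uniform on a coset $UK_y$ of a closed subgroup $K_y\le\mathbb U$, and $K_y$ is $R$-insensitive.*
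2. *If $U$ is scalar and $A$ is an $R$-insensitive kernel, then $AU=cU$ with $c\in\mathcal Y$.*
3. *If $f\in L^2(\mathcal Y\vee\sigma(U))$ is fibrewise invariant under right translation by the commutators of $K_y$, then $f$ is measurable with respect to $\mathcal Y$ and the scalar $R$-eigenfunctions in $\mathcal Y\vee\sigma(U)$.*

*Proof.* (1) The conditional law $\nu$ of $U(x)^{-1}U(x')$ given $x$ is insensitive, hence depends only on $y$. So if $\lambda_y$ is the conditional law of $U$, then $u^{-1}\lambda_y=\nu$ for almost all $u$, and by continuity for all $u\in\operatorname{supp}\lambda_y$. Thus $\nu$ is invariant under left translation by its own support, which makes it the Haar measure of a closed subgroup.

(2) The function $\bar U\cdot AU$ is the conditional expectation of the insensitive function $A(x,x')\bar U(x)U(x')$ given $x$.

(3) By Peter–Weyl, $f$ lies in the closed $\mathcal Y$-span of the coordinates of functions $\rho(U)v$. Here $\rho$ is a finite-dimensional unitary representation of $\mathbb U$, and $v$ is a unit common eigenvector of $\rho(K_y)$. We choose $v$ as a Borel function of $K_y$, so that it is insensitive.

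On each fibre, $\rho(U)v$ stays in one complex line. Hence $\rho(U)v=F\,b(y)$ with $|F|=1$ and a unit vector $b(y)$. The function $F(x)\overline{F(x')}=\langle\rho(U(x')^{-1}U(x))v,v\rangle$ is insensitive. Putting $F=1$ where $v$ is undefined gives a scalar eigenfunction. ∎

If $\Omega$ is generated by $\mathcal Y$ and $U$, then $L^2(\mu_y)$ is the regular representation of $K_y$. The insensitive kernels $\phi(U(x)^{-1}U(x'))$, for continuous $\phi$, act on it by right convolution. We call them **convolution kernels**.

**Lemma 2.8.** *Let $\mathcal Z$ be a factor generated by $\mathcal Y$ and some functions in $\mathcal H_R$. Its countable relatively independent power $\mathcal Z^\infty$ over $\mathcal Y$ is generated by $\mathcal Y$, $\mathcal I_R(\mathcal Z^\infty)$ and one $R$-eigenfunction over $\mathcal Y$.*

*Proof.* Compressing the kernels $AA^*$ to $\mathcal Z$ shows that $\mathcal Z$ is generated over $\mathcal Y$ by ranges of insensitive kernels on $\mathcal Z\times_{\mathcal Y}\mathcal Z$. These ranges are exhausted by countably many insensitive spectral projections $\Pi$ of finite rank.

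On the insensitive set where $\Pi$ has rank $d$, write $\Pi(x,x')=\langle b(x),b(x')\rangle$, where the coordinates of $b\in\mathbb C^d$ are fibrewise orthonormal. The vectors $b(x_1),b(x_2),\dots$ span $\mathbb C^d$ almost surely. Gram–Schmidt turns them into a unitary matrix $U$, which we set equal to the identity off this set.

Both $U^{-1}b(x_i)$ and the product $U^{-1}U'$ of two conditionally independent copies are Borel functions of values of $\Pi$. They are therefore insensitive. Now collect the countably many matrices $U$. ∎

### 2.6 Sated Systems

From now on, $\Sigma$ is identified with a subset of $C$, and **system** means $\Sigma$-system. A **rule** assigns to each system a σ-algebra $\mathcal Y(\Omega)$, such that embeddings $\Omega\to\Omega'$ map $\mathcal Y(\Omega)$ into $\mathcal Y(\Omega')$. A system is **sated** for the rule if
$$\mathbb E[f\mid\mathcal Y(\Omega')]=\mathbb E[f\mid\mathcal Y(\Omega)]$$
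for all $f\in L^2(\Omega)$ and all extensions $\Omega'$.

**Lemma 2.9.** *Given countably many increasing well-ordered chains of rules, every system has an extension that is sated for all of their members.*

*Proof.* We build $\Omega_0\subseteq\Omega_1\subseteq\cdots$. Each step treats a chain $(\mathcal Y_\lambda)$, a rational $r$, and a function $f$ from a countable dense subset of an earlier $L^2(\Omega_i)$. We arrange that every such triple is treated eventually. If some extension has $\|\mathbb E[f\mid\mathcal Y_\lambda]\|_2>r$ for some $\lambda$, take the least such $\lambda$ and pass to such an extension.

Let $\Omega_\infty$ be the inverse limit. If an extension of it has $\|\mathbb E[f\mid\mathcal Y_\mu]\|_2>r$, then the chosen $\lambda$ was at most $\mu$, so the same inequality holds in $\Omega_\infty$. The two conditional expectations thus have equal norms, and hence coincide. ∎

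## 3 A Dual Aldous–Hoover Theorem

### 3.1 Statements of the Theorem

An array $Z(v)$, indexed for each $n$ by all subspaces $v$ of $\Sigma^n$, is **exchangeable** if $(Z(v\circ u))_v\overset d=(Z(v))_v$ for every $n$-dimensional subspace $u$ of every $\Sigma^m$.

**Definition 3.1.** A **Haar tower** is an exchangeable array $Z=(Z_\alpha)_{\alpha<\eta}$, with $\eta$ a countable ordinal and $Z_\alpha(v)\in\mathbb T^{\mathbb N}$, satisfying the following condition. For all $\alpha$ and $n$, the conditional law of $(Z_\alpha(v))_v$ given $(Z_\beta(v))_{\beta<\alpha,\,v}$ is almost surely the uniform measure on a coset of a closed subgroup. Here $v$ runs over the subspaces of $\Sigma^n$.

By Pontryagin duality, such a coset is the solution set of countably many equations $\prod_iz_i^{m_i}=c$ with integer exponents. The equations may depend on the earlier layers. Each of the families of variables in (1) and (2) is a single layer of this kind.

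**Theorem 3.2 (Dual Aldous–Hoover Theorem).** *A word process $X$ is contractable if and only if there are a Haar tower $Z$ and a measurable map $f$ such that*
$$(X(w))_{w\in\Sigma^n}\overset d=\big(f(Z(w))\big)_{w\in\Sigma^n}\qquad\text{for all }n.$$
*The tower can be chosen to consist of $k$ consecutive stages, where stage $\ell$ has the following form.*

1. *It ends with a noise layer. This consists of independent uniform variables $\xi_{\sigma,\sigma(w)}$, for the relations $\sigma$ on $\Sigma$ with $\ell$ classes, and it is independent of all earlier layers.*
2. *Each of its other layers has a rank $1\le j<\ell$. The coordinates of such a layer fall into blocks indexed by the pairs $(\sigma,\sigma(w))$ with $|\Sigma/\sigma|=j$. These blocks are conditionally independent given the earlier layers.*

Thus (1) is the case in which only the noise layers occur. The theorem also has a consequence for random fields without any symmetry.

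**Corollary 3.3.** *For every finite set $K$, every $n$ and every $\epsilon>0$, there is an $N$ with the following property. Every $K$-valued random field on $\Sigma^N$ has an ordered $n$-dimensional subspace on which its law is within total variation distance $\epsilon$ of that of $(f(Z(w)))_{w\in\Sigma^n}$, for some Haar tower $Z$ and some $f$.*

*Proof.* The Graham–Rothschild Theorem [GR] states that, for given $r$, $M$ and number of colours, and for $N$ large, every colouring of the ordered $r$-dimensional subspaces of $\Sigma^N$ is constant inside some ordered $M$-dimensional subspace.

Suppose there are counterexamples with $N\to\infty$, and colour subspaces by their approximate laws. We obtain subspaces of dimension $M\to\infty$ in which, for each $r\le M$, all ordered $r$-dimensional subspaces have laws within $1/M$ of each other. A subsequential limit of these laws is contractable, so Theorem 3.2 gives a contradiction. ∎

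### 3.2 Abelian Structure

For a system $\Omega$, let $\mathcal S^1=\bigvee_e\mathcal I_e$, where $e$ runs over the pairs of letters. Let $\mathcal S^{m+1}$ be generated by $\mathcal S^m$ and all scalar $e$-eigenfunctions over $\mathcal S^m$, for all $e$. These are factors, and they define rules.

**Proposition 3.4.** *Let $\Omega$ be sated for all $\mathcal S^m$. If $f$ is bounded and $\mathbb E[f\mid\mathcal S^m]=0$, then $\|f\|_D=0$ for every list $D$ of $m$ pairs of letters.*

*Proof.* We induct on $m$, for all sated systems at once. For $m=1$ we have $\|f\|_e=\|E_ef\|_2$.

*Step 1: two distinct pairs.* Let $m=2$ and $e_1\ne e_2$. Write $e_i=\{a_i,b_i\}$, where $a_1\ne a_2$ and neither lies in $\{b_1,b_2\}$.

Identify $C$ with $C\times\{0,1\}$, with marked points $(a,0)$. Let $\Omega^\sharp$ be the same probability space, with $G_\Sigma$ now acting through $C\times\{1\}$. Let $\varphi\colon C\times\{0,1\}\to C$ be the projection on $C\times\{1\}$, and on $C\times\{0\}$ a continuous map into $\Sigma$ with $\varphi(a,0)=a$. Then $\iota_\varphi$ embeds $\Omega$ into $\Omega^\sharp$.

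Let $h\in\mathcal F_\pi$ be bounded, where $\pi$ separates the letters, and let $A_a$ be the block containing $a$. Apply (3) to $\iota_\varphi h$, using swaps $t_i$ that exchange $A_{a_i}\times\{1\}$ with a subset of $\varphi^{-1}(b_i)\cap(C\times\{0\})$. If $\varepsilon_i=1$, then the translated partition has $(a_i,1)$ and $(b_i,1)$ in one block. So the corresponding factor in (3) is $e_i$-insensitive in $\Omega^\sharp$, and
$$\|h\|_D^4\le\|h\|_\infty^3\,\big\|\mathbb E[\iota_\varphi h\mid\mathcal S^1(\Omega^\sharp)]\big\|_2 .$$
By approximation the same holds for $f$, and the right-hand side then vanishes by satedness.

In the remaining cases, either $m\ge3$, or $m=2$ and $e_1=e_2$. It suffices to show that every dual function lies in $\mathcal S^m$. Put $\mathcal Y=\mathcal S^{m-1}$.

*Step 2: dual functions lie in each $\mathcal H_{e_i}$.* Let $D_i$ be $D$ without its $i$-th entry. By induction and (4), the vertices of $\Omega^{[D_i]}$ are conditionally independent given their $\mathcal Y$-coordinates, with laws $\mu_y$. Write $F_0,F_1$ for the tensor products of the $f_\varepsilon$ over the faces $\varepsilon_i=0$ and $\varepsilon_i=1$. Then
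$$\Lambda_D(f)=\int_{\Omega^{[D_i]}}E_{e_i}F_0\cdot E_{e_i}F_1.\tag{7}$$
Let $f_0\perp\mathcal H_{e_i}$ have bounded fibre norms. Along a move sequence, conditional independence bounds $|\langle t_nF_0,F_0\rangle|$ by a constant times $\|\mathbb E[t_nf_0\cdot\bar f_0\mid\mathcal Y]\|_2$. This tends to zero by (5) and (6). Hence $E_{e_i}F_0=0$, and $f_0$ is orthogonal to all dual functions.

*Step 3: passing to group extensions.* Let $\mathcal Z$ be generated by $\mathcal Y$ and all dual functions. By the symmetry of $\Lambda_D$, a dual function is unchanged when its entries are projected onto $\mathcal Z$.

Let $\Omega'$ be a sated extension of the countable relative power of $\Omega$ over $\mathcal Y$. Put $\mathcal Y'=\mathcal S^{m-1}(\Omega')$ and $\mathcal Z'=\mathcal Y'\vee\mathcal Z^\infty$. By Lemma 2.8, for each $i$ the factor $\mathcal Z'$ is generated over $\mathcal Y'$ by one $e_i$-eigenfunction $U_i$. Thus each fibre of $\mathcal Z'$ carries the regular representations of compact groups $K^1_y,\dots,K^m_y$. If $e_1=e_2$, we take $U_1=U_2$. We now work in $\mathcal Z'$ over $\mathcal Y'$, where the conditional independence of Step 2 holds again.

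*Step 4: commutation.* Let $A$ be a convolution kernel of $U_i$. By conditional independence, $A$ acts on $L^2$ of the face system for $D_i$ at any chosen vertex. Since $t_nA\to A$, this action commutes with $E_{e_i}$.

By (7), applying $A$ at the vertex $0$ therefore has the same effect on $\Lambda_D$ as applying its transpose at the neighbour of $0$ in direction $i$. Transposes of convolution kernels are convolution kernels. So convolution kernels of $U_i$ map dual functions to dual functions, by changing only the entry at that neighbour. Different directions change different entries. Hence convolution kernels for different directions commute on dual functions.

*Step 5: counting dimensions.* Fix a dual function. Close it under countable dense families of convolution kernels for all directions, and let $V_y$ be the closed span of the resulting functions in the fibre over $y$. For almost every $y$, this space is invariant under each $K^i_y$, and the actions for different $i$ commute on it.

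If $m=2$, then $K^1_y=K^2_y$, so its commutators act trivially on $V_y$. If $m\ge3$, decompose $V_y$ under $K^1_y\times K^2_y\times K^3_y$ into irreducibles $\rho_1\otimes\rho_2\otimes\rho_3$, with $\dim\rho_i=d_i$. In a regular representation, the multiplicity of an irreducible equals its dimension. Therefore
$$d_2d_3\le d_1,\qquad d_1d_3\le d_2,\qquad d_1d_2\le d_3,$$
which forces $d_1=d_2=d_3=1$. Again the commutators of $K^1_y$ act trivially.

By Lemma 2.7(3), the dual function lies in $\mathcal S^m(\Omega')$. For dual functions of $\Omega$, satedness gives measurability with respect to $\mathcal S^m(\Omega)$. ∎

### 3.3 Three Independence Lemmas

Let $P\supseteq\Sigma$ be finite. A relation on $P$ is **anchored** if each class contains a letter. For anchored $R$ with at least two classes, regard $\mathcal I_R$ as a system over the alphabet $P/R$, and let $\mathcal S_R\subseteq\mathcal I_R$ be the join of its factors $\mathcal S^m$. If $R$ has one class, let $\mathcal S_R$ be trivial. Put
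$$\mathcal N_\ell(P)=\bigvee_R\mathcal I_R,\qquad\mathcal S_\ell(P)=\bigvee_R\mathcal S_R,$$
where $R$ runs over the anchored relations with $\ell$ classes. For $2\le\ell\le k$ we have $\mathcal N_{\ell-1}\subseteq\mathcal S_\ell\subseteq\mathcal N_\ell$.

We interpolate between $\mathcal N_{\ell-1}$ and $\mathcal S_\ell$. For a family $\mathcal Y(P)$ and $1\le j<\ell$, let $\mathcal Y^{+j}(P)$ be generated by $\mathcal Y(P)$ and all scalar $R$-eigenfunctions over $\mathcal Y(P)$ that lie in $\mathcal S_\ell(P)$, for anchored $R$ with $j$ classes. For ordinals $\lambda\le\omega_{\ell-1}$, define
$$\mathcal Y_0=\mathcal N_{\ell-1},\qquad\mathcal Y_{\lambda+1}=\mathcal Y_\lambda^{+j(\lambda)},$$
taking joins at limits. Here $j(\lambda)=j$ if $\lambda$ has cofinality $\omega_{j-1}$ with $j\ge2$, and $j(\lambda)=1$ otherwise. The uncountable ordinals serve only to fix an order of steps that is the same in every system. They ensure that
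$$\mathcal Y_\lambda^{+(j-1)}=\mathcal Y_\lambda\qquad\text{whenever }j=j(\lambda)\ge2.\tag{8}$$

To see (8), note that there are only countably many $P$ up to $G_\Sigma$. By separability, the chain is therefore eventually constant below $\lambda$, while ordinals $\mu$ with $j(\mu)=j-1$ are cofinal in $\lambda$.

In particular, $\mathcal Y_{\omega_{\ell-1}}$ is closed under $+(\ell-1)$. An $R$-insensitive $e$-eigenfunction is an $(R\vee e)$-eigenfunction. So by induction on $m$, this last member contains each $\mathcal S^m$ of each $\mathcal I_R$ with $\ell$ classes, and it equals $\mathcal S_\ell$.

All these σ-algebras are rules and are $G_P$-invariant. They also have the following **compatibility**. Let $\varphi$ be a continuous surjection fixing $\Sigma$, with $\varphi(P')=P$, and let $R'$ be the pullback of $R$. Then:

- $\iota_\varphi$ maps each of these σ-algebras at $P$ into the corresponding one at $P'$;
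- it maps $R$-eigenfunctions over $\mathcal Y_\lambda(P)$ to $R'$-eigenfunctions over $\mathcal Y_\lambda(P')$;
- on $\mathcal I_R$, it intertwines the conditional expectations onto $\mathcal S_R$ and $\mathcal S_{R'}$.

For gluings, this follows from Lemma 2.5 by induction on $\lambda$. In general, for each partition $\pi$ there is a gluing that agrees with $\varphi$ on $P'$ and has the same preimage of $\pi$. So $\iota_\varphi$ is a strong limit of the maps of such gluings, and the statements pass to the limit.

**Notation 3.5.** Let $C_n=C\sqcup C^1\sqcup\dots\sqcup C^n$, where each $C^i$ is a copy of $C$ and $q_i\in C^i$ is the copy of one fixed point. Put $P_n=\Sigma\cup\{q_1,\dots,q_n\}$. We identify $C_n$ with $C$ by a homeomorphism fixing $\Sigma$.

An $r$-dimensional subspace $v$ of $\Sigma^n$ gives a surjection $C_n\to C_r$. It is the identity on $C$, and it maps $C^i$ identically onto $C^{v(i)}$ or collapses it to the letter $v(i)$. We denote the induced embedding by $\iota_v$, so that $\iota_{v\circ u}=\iota_u\iota_v$. Anchored relations on $P_n$ correspond to pairs $(\sigma,\sigma(w))$ with $w\in\Sigma^n$.

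For the rest of this subsection, $P=P_n$. We assume that $\Omega$ is sated for all the rules $\mathcal Y_\lambda(P_n)$ and all the rules $\mathcal S^m(\mathcal I_\sigma)$, which Lemma 2.9 permits.

**Lemma 3.6 (Noise independence).** *For anchored $R$ with $\ell$ classes, the σ-algebras $\mathcal I_R$ are conditionally independent given $\mathcal S_\ell(P)$. For $f\in L^2(\mathcal I_R)$, we have $\mathbb E[f\mid\mathcal S_\ell(P)]=\mathbb E[f\mid\mathcal S_R]$.*

*Proof.* The case $\ell=1$ is trivial. Let $\ell\ge2$ and $\sigma=R|_\Sigma$. By Lemma 2.5, $\mathcal I_R$ is isomorphic to $\mathcal I_\sigma$ as a system over $\Sigma/\sigma$. This system is sated for the $\mathcal S^m$, because any extension of it can be joined with $\Omega$ over $\mathcal I_\sigma$.

Let $f\in\mathcal I_R$ be bounded with $\mathbb E[f\mid\mathcal S_R]=0$. By Proposition 3.4, $\|f\|_D=0$ for every nonempty list of pairs not in $R$. Every other anchored relation $R'$ with $\ell$ classes contains such a pair. By (4), $f$ is orthogonal to $\bigvee_{R'\ne R}\mathcal I_{R'}$. The same holds after multiplying $f$ by a bounded $\mathcal S_R$-measurable function, and both assertions follow. ∎

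**Lemma 3.7 (Eigenfunction independence).** *Let $\lambda<\omega_{\ell-1}$, $\mathcal Y=\mathcal Y_\lambda(P)$ and $j=j(\lambda)$. For anchored $R$ with $j$ classes, let $\mathcal E_R$ be the group of scalar $R$-eigenfunctions over $\mathcal Y$ in $\mathcal S_\ell(P)$. Then the σ-algebras $\mathcal Y\vee\sigma(\mathcal E_R)$ are conditionally independent given $\mathcal Y$.*

*Proof.* We may assume $j\ge2$. For $F\in\mathcal E_R$, Lemma 2.7(1) gives $F^\circ:=F-\mathbb E[F\mid\mathcal Y]=F1_B$ with $B\in\mathcal I_R$. We first prove that
$$E_e(F^\circ\otimes\overline{F^\circ})=0\qquad\text{for every pair }e\text{ not in }R.\tag{9}$$

Put $Q=R\vee e$, which has $j-1$ classes. The kernel in (9) is $R$-insensitive, so by (5) it suffices to show that the projection $f$ of $F^\circ$ onto $\mathcal H_Q$ vanishes. By Lemma 2.7(2), $F$ is fibrewise an eigenvector of every $Q$-insensitive kernel and of its adjoint. Hence $f=F1_{B'}$ for some $\mathcal Y$-measurable $B'\subseteq B$.

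Let $\mathcal Z$ be the $G_P$-invariant σ-algebra generated by $\mathcal Y$ and $f$. In the countable relative power of the $P$-system $\Omega$ over $\mathcal Y$, let $\mathcal J$ be the $R$-insensitive factor. The ratio of two copies of $F$, or of any translate of $F$, lies in $\mathcal J$. Therefore $\mathcal Z^\infty\subseteq\mathcal Z\vee\mathcal J$.

We next realize $\Omega\vee\mathcal J$ inside an extension of $\Omega$ as a $\Sigma$-system. Choose a gluing $\varphi$ from $P$ to $\Sigma$ that fixes $\Sigma$ and sends each point to a letter in its $R$-class. By Lemma 2.5, $\mathcal J$ corresponds to a $\Sigma$-system $\mathcal J_0$ extending $\mathcal I_\sigma$, where $\sigma=R|_\Sigma$. Put $\Omega'=\Omega\times_{\mathcal I_\sigma}\mathcal J_0$. Then $\iota_\varphi\mathcal J_0$ is a copy of $\mathcal J$ in $\Omega'$. Both $\mathcal J$ and this copy are independent of $\Omega$ over $\mathcal I_R(\Omega)$, since $E_R$ commutes with the conditional expectation onto $\Omega$. Thus $\Omega\vee\mathcal J$ embeds into $\Omega'$ as a $P$-system, compatibly with $\Omega$.

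Let $\mathcal Y'$ be $\mathcal Y_\lambda(P)$ computed in $\Omega'$. It contains $\mathcal Y$ and $\mathcal I_R(\Omega')$, hence also $\mathcal J$. By Lemma 2.8, the factor $\mathcal Y'\vee\mathcal Z=\mathcal Y'\vee\mathcal Z^\infty$ is generated over $\mathcal Y'$ by a $Q$-eigenfunction. This factor lies in $\mathcal S_\ell(P)$ of $\Omega'$.

The convolution kernels of that eigenfunction are $R$-insensitive, so they act on $f$ by scalars, again by Lemma 2.7(2). Thus the fibre group acts on $f$ by a character. Lemma 2.7(3) and (8) give $f\in\mathcal Y'$. By satedness $f\in\mathcal Y$, and so $f=\mathbb E[F^\circ1_{B'}\mid\mathcal Y]=0$. This proves (9).

We now show by induction on $s$ that any $s$ of the σ-algebras are conditionally independent. Let $F_i\in\mathcal E_{R_i}$ for distinct $R_1,\dots,R_s$ with $s\ge2$, and put $\Phi=F_1^\circ F_2\cdots F_s$. It suffices to show that $\mathbb E[\Phi\mid\mathcal Y]=0$.

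Choose a pair $e$ in $R_2$ but not in $R_1$, and a move sequence $t_n$ for it. The function $t_nF_2\cdot\bar F_2$ is asymptotically $\mathcal Y$-measurable. The other factors of $t_n\Phi\cdot\bar\Phi$ are conditionally independent by induction. Hence, by (6) and (9),
$$\big\|\mathbb E[t_n\Phi\cdot\bar\Phi\mid\mathcal Y]\big\|_2\le\big\|\mathbb E[t_nF_1^\circ\cdot\overline{F_1^\circ}\mid\mathcal Y]\big\|_2+o(1)\longrightarrow0.$$
So $E_e(\Phi\otimes\bar\Phi)=0$. Its integral is $\|\mathbb E[\Phi\mid\mathcal Y]\|_2^2$, which therefore vanishes. ∎

The last lemma removes the dependence on the internal structure of the sets $C^i$. Let $L\le G_P$ be the group of homeomorphisms that fix $C\subseteq C_n$ pointwise and preserve each $C^i$. Let $E_L$ be the projection onto the $L$-invariant functions, and let $\mathcal X_n$ be the σ-algebra of $L$-invariant events of $\Omega$.

Repeated use of Lemma 2.4 shows that $\mathcal X_n$ is generated by the $\mathcal F_\pi$ for which $\pi$ splits no $C^i$. The same description of the $L$-invariant events holds in any $P$-system. In particular $\iota_v\mathcal X_r\subseteq\mathcal X_n$. Also, $E_L$ commutes with the conditional expectation onto every $G_P$-invariant σ-algebra.

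**Lemma 3.8 (Descent).** *Let $\mathcal Y$ be $G_P$-invariant. For some anchored relations $R$, let $\mathcal E_R$ be a set of bounded functions $f$ such that $f\otimes\bar f$ is $R$-insensitive on $\Omega\times_{\mathcal Y}\Omega$. Suppose that each $\mathcal E_R$ contains $1$ and is closed under products, conjugation and all $\iota_\varphi$ with $\varphi$ fixing $P$. Suppose also that the σ-algebras $\mathcal Y\vee\sigma(\mathcal E_R)$ are conditionally independent given $\mathcal Y$.*

*Then $\big(\mathcal Y\vee\bigvee_R\sigma(\mathcal E_R)\big)\cap\mathcal X_n$ is generated by $\mathcal Y\cap\mathcal X_n$ and the $\mathcal X_n$-measurable members of the sets $\mathcal E_R$.*

*Proof.* Let $\mathcal A_R$ be generated by $\mathcal Y$ and the $\mathcal X_n$-measurable members of $\mathcal E_R$. For $f\in\mathcal E_R$, consider $A=E_L(f\otimes\bar f)$. This kernel is $L$-invariant and $R$-insensitive. It is therefore approximated by $\mathcal F_\rho$-measurable kernels, where $\rho$ splits no $C^i$ and separates no $R$-related points.

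Since $R$ is anchored, each block of $\rho$ that contains some $C^i$ also meets the base copy $C$. So there is a continuous surjection $\varphi$ that fixes $P$, collapses each $C^i$ to $q_i$, and maps each block of $\rho$ onto itself. Then $\iota_\varphi A$ is close to $A$. Moreover, $\iota_\varphi A$ is a limit of convex combinations of kernels $f'\otimes\bar f'$, where $f'=\iota_\varphi gf$ with $g\in L$. Each such $f'$ is an $\mathcal X_n$-measurable member of $\mathcal E_R$. Hence the range of $A$ lies in $L^2(\mathcal A_R)$.

Let $\Pi$ be the fibrewise projection onto the closed range of $A$, and write $f=f^0+f^1$ with $f^0=\Pi f$. Since $\Pi$ commutes with $L$,
$$E_L(f^1\otimes\overline{f^1})=(1-\Pi)A(1-\Pi)=0.$$

Now expand a product $h\prod_Rf_R$, with bounded $h\in\mathcal Y$ and $f_R\in\mathcal E_R$. If a term $\Phi$ contains a factor $f^1$, then conditional independence gives
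$$|\langle g\Phi,g'\Phi\rangle|\le\text{const}\cdot\big\|\mathbb E[gf^1\cdot\overline{g'f^1}\mid\mathcal Y]\big\|_2\qquad(g,g'\in L).$$
Average over $g,g'$ with weights for which the average of $g(f^1\otimes\overline{f^1})$ has small norm. This shows that $E_L\Phi=0$.

The remaining term lies in $\bigvee_R\mathcal A_R$. There $E_L(h\chi)=E_L(h)\chi$ for $h\in\mathcal Y$ and for products $\chi$ of $\mathcal X_n$-measurable members of the $\mathcal E_R$. The claim follows, as the products $h\prod_Rf_R$ span a dense subspace. ∎

### 3.4 Proof of the Dual Aldous–Hoover Theorem

A pointwise function of a Haar tower is exchangeable by definition. Conversely, let $X$ be contractable. By Theorem 2.2, it is exchangeable.

*The system.* Consider the continuous maps $z\colon C\to\Sigma$ that fix $\Sigma$. If $\pi$ separates the letters and has $n$ further blocks, then the maps constant on its blocks are indexed by $\Sigma^n$. Assign to them the law of $X$ on $\Sigma^n$. Exchangeability makes these laws consistent and $G_\Sigma$-invariant, so they define a system with coordinates $X(z)$.

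Fix one coordinate $X_0$. Then $(\iota_wX_0)_{w\in\Sigma^n}$ has the law of $X$ on $\Sigma^n$. Pass to an extension $\Omega$ that is sated as in Section 3.3.

For each $n$, intersect the chain
$$\mathcal N_1\subseteq\cdots\subseteq\mathcal N_{\ell-1}=\mathcal Y_0\subseteq\mathcal Y_1\subseteq\cdots\subseteq\mathcal S_\ell\subseteq\mathcal N_\ell\subseteq\cdots\subseteq\mathcal N_k,$$
evaluated at $P_n$, with $\mathcal X_n$. Since $E_L$ preserves each member, this operation commutes with increasing joins. Also, conditioning an $\mathcal X_n$-measurable variable on a member is the same as conditioning on its intersection with $\mathcal X_n$. We attach one layer to each step of the chain.

*Eigenfunction layers.* Consider a step from $\mathcal Y_\lambda$ to $\mathcal Y_{\lambda+1}$. For each $r$, choose a sequence $(F_{r,i})_i$ that is dense among the $\mathcal X_r$-measurable members of the groups $\mathcal E_R$ of Lemma 3.7 at $P_r$. For an $r$-dimensional subspace $v$ of $\Sigma^n$, define
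$$Z_\lambda(v)=(\iota_vF_{r,i})_i.$$

By compatibility, every coordinate of this array is an $\mathcal X_n$-measurable member of some $\mathcal E_R$ at $P_n$. Group the coordinates according to $R$. Given $\mathcal Y_\lambda(P_n)$, each group is uniform on a coset by Lemma 2.7(1), and the groups are independent by Lemma 3.7. So the whole layer is uniform on a coset, and it has the block structure claimed in the theorem.

By Lemma 3.8, the layer generates $\mathcal Y_{\lambda+1}(P_n)\cap\mathcal X_n$ over $\mathcal Y_\lambda(P_n)\cap\mathcal X_n$. Indeed, the coordinates at $v=\mathrm{id}$ already do so.

*Noise layers.* Consider the step from $\mathcal S_\ell$ to $\mathcal N_\ell$. For each $\sigma$ with $\ell$ classes, choose a real variable $T_\sigma$ that generates $\mathcal I_\sigma$. Let $H_\sigma$ be its conditional distribution function given $\mathcal S_\sigma$.

If $R$ corresponds to $(\sigma,\sigma(w))$, then $\mathcal I_R\cap\mathcal X_n=\iota_w\mathcal I_\sigma$, and $\iota_wT_\sigma$ depends only on $\sigma(w)$. Apply Lemmas 3.6 and 3.8 with $\mathcal E_R=L^\infty(\mathcal I_R)$. They show that these variables generate $\mathcal N_\ell(P_n)\cap\mathcal X_n$ over $\mathcal S_\ell(P_n)\cap\mathcal X_n$. By Lemma 3.6 and compatibility, they are conditionally independent given the latter σ-algebra, with conditional distribution functions $\iota_wH_\sigma$.

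Adjoin uniform variables $V_{\sigma,\sigma(w)}$ on $[0,1]$, independent of each other and of $\Omega$, and put
$$\xi_{\sigma,\sigma(w)}=(1-V_{\sigma,\sigma(w)})\,\iota_w\big(H_\sigma(T_\sigma-)\big)+V_{\sigma,\sigma(w)}\,\iota_w\big(H_\sigma(T_\sigma)\big).$$
These randomized probability transforms are independent and uniform, and they are independent of all earlier layers. Together with $\iota_w\mathcal S_\sigma$, they determine $\iota_wT_\sigma$.

The noise layer has the coordinates $\exp(2\pi i\,\xi_{\sigma,\sigma(w)})$ at a word $w$. All its other coordinates, including those at subspaces of positive dimension, equal $1$. It is uniform on a closed subgroup.

*Conclusion.* Keep the $k$ noise layers, and those eigenfunction layers at which the intersected chain grows for some $n$. By separability, only countably many layers remain.

By transfinite induction, the retained layers preceding any step generate a σ-algebra that contains the corresponding member of the intersected chain. That σ-algebra is contained in the join of this member with the earlier auxiliary variables $V$. These variables are independent of $\Omega$, so the conditional laws found above are also the conditional laws given the earlier layers.

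The layers are jointly exchangeable. Indeed, the maps $\iota_u$ preserve measure and satisfy $\iota_{v\circ u}=\iota_u\iota_v$, and substitution into a subspace sends distinct words over $\Sigma/\sigma$ to distinct words. Hence the layers form a Haar tower $Z$.

For $n=0$, the last member $\mathcal N_k(\Sigma)\cap\mathcal X_0$ is the full σ-algebra of $\Omega$. So $X_0=f(Z(\varnothing))$ for some measurable $f$, where $\varnothing$ is the empty word. Applying $\iota_w$ gives $\iota_wX_0=f(Z(w))$ for every word $w$, which is the required representation. ∎
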